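\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\kap}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Err}{\mathcal{E}^\eps}
\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\ww}{\boldsymbol{w}}
\newcommand{\f}{\boldsymbol{f}}
\newcommand{\n}{\boldsymbol{n}}
\newcommand{\tg}{\boldsymbol{t}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\Tht}{\boldsymbol{\Theta}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
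\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Separation and the vanishing viscosity limit]
{Boundary layer separation and the vanishing viscosity limit for planar flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the relation between boundary layer separation and the vanishing viscosity limit for planar flows, without symmetry or analyticity. Suppose that the mean speed of the fluid stays bounded in layers of width proportional to the viscosity, as it does if the vorticity is bounded in $L^1$ or the velocity is bounded. We prove that the limit holds unless the wall shear stress changes sign, with amplitude of order one, on the length and time scale of the viscosity itself. For such flows, separation on any coarser scale cannot destroy the limit, however strong it is. If the vorticity on the wall is bounded from one side, the limit holds with no other hypothesis. The proof rests on a Liouville theorem for statistically stationary flows in a half-plane. In addition, we estimate the rate of convergence by the vorticity produced at the wall, and we show, in two and three dimensions, that the limit holds for bounded flows whose vorticity is bounded in $L^1$.
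\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This article is about slightly viscous, incompressible fluids that adhere to a rigid wall, and about what must happen at the wall if such a fluid fails to behave like an ideal one. Let $\Omega\subset\R^n$ be a bounded domain with boundary $\Gamma$ of class $C^\infty$ and outer unit normal $\n$. We take $n=2$ unless we say otherwise. The Navier-Stokes equations with viscosity $\eps\in(0,1)$ are
\begin{equation}\label{e:NSE}
\left\{\begin{array}{rll}
\pa_t\uu^\eps+(\uu^\eps\cdot\nabla)\uu^\eps&=-\nabla p^\eps+\eps\Delta\uu^\eps+\f,&\text{in }\Omega\times(0,T),\\
\dv\uu^\eps&=0,&\text{in }\Omega\times(0,T),\\
\uu^\eps&=0,&\text{on }\Gamma\times(0,T),\\
\uu^\eps|_{t=0}&=\uu_0,&\text{in }\Omega,
\end{array}\right.
\end{equation}
and the Euler equations are
\begin{equation}\label{e:EE}
\left\{\begin{array}{rll}
\pa_t\uu^0+(\uu^0\cdot\nabla)\uu^0&=-\nabla p^0+\f,&\text{in }\Omega\times(0,T),\\
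\dv\uu^0&=0,&\text{in }\Omega\times(0,T),\\
\uu^0\cdot\n&=0,&\text{on }\Gamma\times(0,T),\\
\uu^0|_{t=0}&=\uu_0,&\text{in }\Omega.
\end{array}\right.
\end{equation}
The data $\uu_0$ and $\f$ are smooth up to the boundary and independent of $\eps$. The field $\uu_0$ is divergence free and tangent to $\Gamma$, but it may be ill-prepared, that is, it need not vanish on $\Gamma$. We let $\uu^0$ be a smooth solution of \eqref{e:EE} on $[0,T]$ and $\uu^\eps$ a Leray-Hopf solution of \eqref{e:NSE}, with vorticity $\omega^\eps=\curl\uu^\eps$. In the plane $T$ is arbitrary, and $\uu^\eps$ is unique and smooth on $\overline\Omega\times(0,T]$.

The \emph{vanishing viscosity limit} is the statement that
\begin{equation}\label{e:VV}
\uu^\eps\to\uu^0\quad\text{in }L^\infty(0,T;L^2(\Omega)).
\end{equation}
Whether it holds in general is open. It is known for short times if the data are analytic \cite{SC98} or the initial vorticity vanishes near the wall \cite{Mae14}, and for several classes of symmetric flows; see \cite{MM18} for a survey. For plane-parallel channel flows and parallel pipe flows, Gie, Kelliher, Lopes Filho, Mazzucato and Nussenzveig Lopes \cite{GKLMN} obtained the optimal rate $\eps^{1/4}$ and a uniform $L^1$ bound on the vorticity, using Lighthill's description of vorticity production \cite{Lig63}. They point out two gaps in the general theory. The $L^1$ bound does not give the compactness needed for \eqref{e:VV}. Moreover, although \emph{boundary layer separation} is the usual reason to doubt \eqref{e:VV}, no precise link between the two has been established. Our purpose is to supply such a link for planar flows.

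There is a large literature on criteria for \eqref{e:VV}. Kato \cite{Kato84} proved that it is equivalent to the vanishing of the dissipation in a layer of width proportional to $\eps$. Variants appear in \cite{TW97,Wang01,Kel07,CEIV17,Kel17}, results under hypotheses in the interior in \cite{CLNV19,BLN26}, and an unconditional bound on the size of a possible failure in \cite{VY23}. One-sided criteria are given in \cite{Mat94,BT13,CKV15}. To explain their sign, let $U$ be the slip velocity of $\uu^0$ and $\tau^\eps$ the wall shear stress of $\uu^\eps$. The energy of $\uu^\eps-\uu^0$ is fed by the integral of $U\tau^\eps$ over the wall, and these criteria bound $U\tau^\eps$, or the corresponding vorticity near the wall, from \emph{above}. A layer that does not separate satisfies the opposite inequality, $U\tau^\eps\ge0$. The energy method gives no information about such a layer.

Our main result, Theorem \ref{T:main}, shows that it is the changes of sign of $\tau^\eps$ that matter, and only those that occur at Kato's scale. Assume that the mean speed in Kato's layers is bounded. This is necessary for \eqref{e:VV}, and it follows from either an $L^1$ bound on the vorticity or an $L^\infty$ bound on the velocity. Then:
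\begin{quote}
\emph{If the vanishing viscosity limit fails, then $\tau^\eps$ takes both signs, with amplitude of order one, on a fixed positive fraction of the space-time cells of the wall whose size is a fixed multiple of $\eps$.}
\end{quote}
In particular, \eqref{e:VV} holds if there is no backflow at the wall. It also holds if the separation points trace out $o(\eps^{-2})$ curves of total length $o(1/\eps)$ in $\Gamma\times(0,T)$, with no restriction on the size of the shear stress on either side of them. Thus neither an isolated separation \cite{vDS80,EE97} nor reversals on the scales $\eps^{1/2}$ and $\eps^{3/4}$ of the known instabilities \cite{GN19} can by themselves destroy the limit. (See \cite{CB26} for a recent study of detachment in planar flows.) If $\omega^\eps$ is bounded from one side on the wall, the assumption on the mean speed is not needed.

The proof magnifies the flow by the factor $1/\eps$ at a randomly chosen point of the wall. The limit is a statistically stationary solution in a half-plane, and we show that it vanishes if its wall shear stress has a sign. Blow-up at a random point is familiar in the calculus of variations \cite{AM01,SS12}. The closest Liouville theorem that we know is that of Giga, Hsu and Maekawa \cite{GHM14}, for bounded ancient solutions with nonnegative vorticity and type I decay in time. Here there is no decay and no pointwise bound, and the sign is assumed only on the wall. We use the renormalization of DiPerna and Lions \cite{DL89} and the symmetrization of Delort and Schochet \cite{Del91,Sch95}. The main new point is that the no-slip condition turns a sign on the vorticity into a pointwise bound on its Poisson integral, and this bound prevents momentum from being carried across many scales.

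In Section \ref{S:overview} we recall the form of Kato's argument that we need. In Section \ref{S:Lighthill} we use the Lighthill principle to prove that
\[
\|\uu^\eps-\uu^0\|_{L^\infty(0,T;L^2)}\le\kap\,\eps^{1/4}(1+\Pi^\eps)^{1/4},
\]
where $\Pi^\eps$ is the total variation of the wall pressure, integrated in time. This extends the conclusions of \cite{GKLMN} to every planar flow with bounded vorticity production. Section \ref{S:main} contains the main theorem. In Section \ref{S:bounded} we show, for $n=2,3$, that a bounded flow can violate \eqref{e:VV} only if the $L^1$ norm of its vorticity is at least of order $\log(1/\eps)$. Sections \ref{S:Lighthill}, \ref{S:main} and \ref{S:bounded} are independent of one another.

All of these results are criteria, and they do not settle \eqref{e:VV} in general. We do not know whether the assumption on the mean speed can be removed from Theorem \ref{T:main}, or whether the $L^1$ bound alone implies \eqref{e:VV}.

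\begin{notation}
We write $\kap$ for constants that depend only on $\Omega$, $T$, $\f$ and $\uu^0$. The positive and negative parts of $h$ are $h_\pm\ge0$. The space $V$ consists of the divergence-free fields in $H^1_0(\Omega)$. The function $d$ is smooth on $\overline\Omega$, positive in $\Omega$, and equal to the distance to $\Gamma$ near $\Gamma$. We set $\Gamma_\delta=\{0<d<\delta\}$ and $\Sigma=\Gamma\times(0,T)$. In the plane, $\tg=\n^\perp$ is the unit tangent, extended along the normals, and on $\Sigma$
\[
U=\uu^0\cdot\tg,\qquad \tau^\eps=-\eps\,\pa_{\n}\uu^\eps\cdot\tg=-\eps\,\omega^\eps .
\]
\end{notation}

\section{Kato's layer: an overview}\label{S:overview}

In this section $n=2$ or $3$. We measure the error by
\[
\Err=\|\uu^\eps-\uu^0\|^2_{L^\infty(0,T;L^2)}+D^\eps,\qquad D^\eps=\eps\int_0^T\|\nabla\uu^\eps\|_{L^2}^2\,dt .
\]
By the energy inequality, $D^\eps\le\kap$, and \eqref{e:VV} is equivalent to $\Err\to0$. The inequalities of Hardy and Poincar\'e give
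\begin{equation}\label{e:Poincare}
\int_0^T\!\!\int_\Omega\frac{|\uu^\eps|^2}{d^2}\le\frac{\kap D^\eps}{\eps},\qquad
\int_0^T\!\!\int_{\Gamma_\delta}|\uu^\eps|^2\le\frac{\kap\delta^2D^\eps}{\eps}.
\end{equation}
The next lemma is the argument of \cite{Kato84}, with a general profile for the corrector.

\begin{lemma}\label{L:Kato}
Let $\delta$ be small, and let $g\in C_c^\infty([0,\delta))$ satisfy $g(0)=0$, $g'(0)=1$ and $|g'(z)|+|zg''(z)|\le\kap$. Then
\[
\Err\le\kap\Big(\eps^{\frac12}+\delta^{\frac12}+\frac{\delta^2}{\eps}
+\int_0^T\!\!\int_\Omega|g''(d)|\,|\uu^\eps|\,|\uu^\eps\cdot\nabla d|
+\eps\int_0^T\!\!\int_\Omega|g'''(d)|\,|\uu^0|\,|\uu^\eps|\Big).
\]
\end{lemma}

\begin{proof}
Define the corrector by
\begin{equation}\label{e:corrector}
\Theta_i=\pa_j\big(g(d)(u^0_i\pa_jd-u^0_j\pa_id)\big).
\end{equation}
It is divergence free, supported in $\overline{\Gamma_\delta}$, and equal to $\uu^0$ on $\Gamma$. With $\bb=\uu^0-(\uu^0\cdot\nabla d)\nabla d$, we have on $\Gamma_\delta$
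\[
|\Tht|+|\pa_t\Tht|\le\kap,\qquad \nabla\Tht=g''(d)\,\bb\otimes\nabla d+O(1),\qquad \Delta\Tht=g'''(d)\,\bb+O(1/d).
\]
Test \eqref{e:NSE} with $\uu^0-\Tht$, and use \eqref{e:EE} and the energy inequality. For $\ww=\uu^\eps-\uu^0$ this gives
\begin{align*}
\tfrac12\|\ww(t)\|_{L^2}^2+\eps\int_0^t\|\nabla\uu^\eps\|_{L^2}^2
\le{}&\int_0^t\big[\eps(\nabla\uu^\eps,\nabla\uu^0)-(\ww\cdot\nabla\uu^0,\ww)\big]-(\uu^\eps,\Tht)\big|_0^t\\
&+\int_0^t\big[(\uu^\eps,\pa_t\Tht+\eps\Delta\Tht)+(\uu^\eps\otimes\uu^\eps,\nabla\Tht)+(\f,\Tht)\big].
\end{align*}
The conclusion follows from \eqref{e:Poincare} and Gr\"onwall's inequality.
\end{proof}

\begin{cor}\label{C:Kato}
If $\displaystyle\frac1\eps\int_0^T\!\!\int_{\Gamma_\eps}|\uu^0|\,|\uu^\eps|\to0$, then \eqref{e:VV} holds.
\end{cor}

\begin{proof}
Fix $a\in(0,1)$. Take $\delta=a\eps$ and $g(z)=z\eta(z/\delta)$, where $\eta$ is a cut-off equal to $1$ near $0$. In Lemma \ref{L:Kato}, the first integral is at most $\kap a$ by \eqref{e:Poincare}, and the second term with an integral tends to zero by hypothesis. Hence $\limsup\Err\le\kap a$ for every $a$.
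\end{proof}

\section{Lighthill principle for planar flows}\label{S:Lighthill}

In the plane, $\Delta\uu^\eps=\nabla^\perp\omega^\eps$. Taking the curl of \eqref{e:NSE}, and restricting \eqref{e:NSE} to the wall, we find that for $t>0$
\begin{equation}\label{e:vort}
\left\{\begin{array}{rll}
\pa_t\omega^\eps+\uu^\eps\cdot\nabla\omega^\eps-\eps\Delta\omega^\eps&=\curl\f,&\text{in }\Omega,\\
\eps\,\pa_{\n}\omega^\eps&=(\nabla p^\eps-\f)\cdot\tg,&\text{on }\Gamma .
\end{array}\right.
\end{equation}
The boundary condition is the Lighthill principle. Accordingly, we measure vorticity production by
\[
\Pi^\eps=\int_\Sigma|\nabla p^\eps\cdot\tg|\in[0,\infty].
\]

\begin{theorem}\label{T:Lighthill}
For every planar flow,
\[
\Err\le\kap\sqrt{\eps(1+\Pi^\eps)},\qquad \|\omega^\eps\|_{L^\infty(0,T;L^1)}\le\kap(1+\Pi^\eps).
\]
In particular, \eqref{e:VV} holds if $\Pi^\eps=o(1/\eps)$, and it holds with the rate $\eps^{1/4}$ if $\Pi^\eps$ is bounded.
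\end{theorem}

When $\Pi^\eps$ is bounded, \cite[Corollary C.2]{GKLMN} then shows that $\omega^\eps$ converges, as a measure, to $\curl\uu^0$ plus a vortex sheet of strength $-U$. Circularly symmetric flows have $\Pi^\eps=0$, so the rate $\eps^{1/4}$ cannot be improved. The threshold $1/\eps$ corresponds to a pressure of order one that oscillates at Kato's scale. Conditions on the wall pressure were first used by Temam and Wang \cite{TW97}, in a channel and in $L^2$-based norms. The truncation in the proof is that of \cite{BG89}.

\begin{proof}
Assume that $\Pi^\eps<\infty$ and put $A=1+\Pi^\eps$. Let $T_k(r)=\max(-k,\min(r,k))$ and $\Phi_k(r)=\int_0^rT_k$. Multiply \eqref{e:vort} by $T_k(\omega^\eps)$ and integrate over $\Omega\times(t_1,t)$. Then let $t_1\to0$ along the sequence given by Lemma \ref{L:initial}. We obtain
\begin{equation}\label{e:trunc}
\int_\Omega\Phi_k(\omega^\eps(t))+\eps\int_0^t\!\!\int_\Omega|\nabla T_k(\omega^\eps)|^2\le\kap kA .
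\end{equation}
Dividing by $k$ and letting $k\to0$ gives the $L^1$ bound.

Next we apply the trace inequality $\|h\|_{L^2(\Gamma)}^2\le\kap\|h\|_{L^2}\|h\|_{H^1}$ to $h=T_k(\omega^\eps)$. By \eqref{e:trunc},
\[
k^2\,\big|\{|\omega^\eps|>k\}\cap\Sigma\big|\le\kap\Big(\frac{D^\eps}{\eps}\Big)^{\frac12}\Big(\frac{kA}{\eps}\Big)^{\frac12}+\frac{\kap D^\eps}{\eps}.
\]
With $k=\lambda/\eps$, this reads
\[
|\{|\tau^\eps|>\lambda\}|\le\kap(\eps AD^\eps)^{\frac12}\lambda^{-\frac32}+\kap\eps D^\eps\lambda^{-2}.
\]
Since $\Sigma$ has finite measure, integration in $\lambda$ gives
\[
\int_\Sigma|\tau^\eps|\le\kap(\eps AD^\eps)^{\frac13}+\kap(\eps D^\eps)^{\frac12}.
\]
On the other hand, $\ww=\uu^\eps-\uu^0$ satisfies
\[
\frac12\frac{d}{dt}\|\ww\|_{L^2}^2+\eps\|\nabla\uu^\eps\|_{L^2}^2=\eps(\nabla\uu^\eps,\nabla\uu^0)-(\ww\cdot\nabla\uu^0,\ww)+\int_\Gamma U\tau^\eps .
\]
By Gr\"onwall's inequality, and because $D^\eps\le\Err$,
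\[
\Err\le\kap\big(\eps+(\eps A\Err)^{\frac13}+(\eps\Err)^{\frac12}\big).
\]
Young's inequality completes the proof.
\end{proof}

\section{Flows without separation at Kato's scale}\label{S:main}

\subsection{Hypotheses and convergence result}

We say that \emph{the mean speed is bounded} if
\begin{equation}\tag{M}\label{M}
\sup_{K\ge1}\ \limsup_{\eps\to0}\ \frac1{K\eps}\int_0^T\!\!\int_{\Gamma_{K\eps}}|\uu^\eps|<\infty .
\end{equation}
This holds if $\uu^\eps$ is bounded in $L^\infty$. By Lemma \ref{L:Green}, it also holds if $\omega^\eps$ is bounded in $L^1(\Omega\times(0,T))$.

For $(\xi,t)\in\Sigma$ and $K\ge1$, we measure the two signs of the wall shear stress, and of the tangential velocity, in a cell of size $K\eps$:
\begin{align*}
S^\eps_\pm(K;\xi,t)&=\frac1{\eps^2}\int_{|t'-t|<K\eps}\int_{\Gamma\cap B(\xi,K\eps)}(\tau^\eps)_\pm,\\
F^\eps_\pm(K;\xi,t)&=\frac1{\eps^3}\int_{|t'-t|<K\eps}\int_{\Gamma_\eps\cap B(\xi,K\eps)}(\uu^\eps\cdot\tg)_\pm .
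\end{align*}
Here $t'$ is restricted to $(0,T)$. Let $\Sigma_0=\{U\ne0\}\subset\Sigma$. The absence of separation at Kato's scale can be expressed in either of two ways:
\begin{align}
&\text{for every $K$, }\ \min(S^\eps_+,S^\eps_-)\to0\ \text{ in measure on }\Sigma_0;\tag{S}\label{S}\\
&\text{for every $K$, }\ \min(F^\eps_+,F^\eps_-)\to0\ \text{ in measure on }\Sigma_0.\tag{F}\label{F}
\end{align}
Neither condition limits the size of the dominant sign. That sign may vary from cell to cell and need not agree with the sign of $U$.

\begin{theorem}\label{T:main}
Let $n=2$.
\begin{enumerate}
\item[(i)] If \eqref{M} and \eqref{S} hold, then the vanishing viscosity limit \eqref{e:VV} holds.
\item[(ii)] The vanishing viscosity limit \eqref{e:VV} holds if and only if \eqref{M} and \eqref{F} hold.
\end{enumerate}
The same statements are true along any sequence $\eps_j\to0$.
\end{theorem}

\begin{cor}\label{C:cases}
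Suppose that $\omega^\eps$ is bounded in $L^1(\Omega\times(0,T))$, or that $\uu^\eps$ is bounded in $L^\infty$. Then each of the following implies \eqref{e:VV}:
\begin{enumerate}
\item[(a)] the $\eps$-neighborhood in $\Sigma$ of the set $\{\tau^\eps=0\}$ of separation points has measure tending to zero;
\item[(b)] the reversed stress vanishes in the limit, that is, $\int_\Sigma(U\tau^\eps)_-\to0$;
\item[(c)] the family $(\tau^\eps)$ is precompact in $L^1(\Sigma)$.
\end{enumerate}
\end{cor}

\begin{cor}\label{C:sign}
Suppose that $\omega^\eps\ge-M$ on $\Sigma$, or that $\omega^\eps\le M$ on $\Sigma$, with $M\ge0$ independent of $\eps$. Then $\omega^\eps$ is bounded in $L^\infty(0,T;L^1(\Omega))$ and \eqref{e:VV} holds.
\end{cor}

We postpone the proofs until Section \ref{S:proof}.

\subsection{A Liouville theorem for wall flows}\label{S:Liouville}

In this subsection $(x,z)\in\R^2$ is the space variable, $s\in\R$ is time, and $\nabla$ and $\Delta$ act in space. Let $\mathcal X=L^2_{loc}(\R^3;\R^2)$. If $\vv\in\mathcal X$ is divergence free and $\nabla\vv\in L^2_{loc}$, we put
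\[
\zeta=\pa_zv_1-\pa_xv_2,\qquad L(\vv,\varphi)=\int\zeta\,(\pa_s\varphi+\vv\cdot\nabla\varphi+\Delta\varphi),\quad\varphi\in C_c^\infty(\R^3).
\]
Integration by parts gives
\begin{equation}\label{e:L}
L(\vv,\varphi)=\int(v_2\pa_x-v_1\pa_z)(\pa_s\varphi+\Delta\varphi)+(v_2^2-v_1^2)\pa_x\pa_z\varphi+v_1v_2(\pa_x^2-\pa_z^2)\varphi,
\end{equation}
so $L(\cdot,\varphi)$ extends to a continuous function on $\mathcal X$.

We call $\vv$ a \emph{wall flow} if, in addition, $\vv=0$ for $z<0$ and $L(\vv,\varphi)=0$ whenever $\varphi$ is supported in $\{z>0\}$. Thus $\zeta$ solves the vorticity equation with unit viscosity in the half-plane, and $\vv$ satisfies the no-slip condition. The stream function $\psi=\int_0^zv_1$ satisfies $\vv=(\pa_z\psi,-\pa_x\psi)$ and $\Delta\psi=\zeta$, and $\psi=0$, $\nabla\psi=0$ on the wall. We first define the wall shear stress of such a flow.

\begin{lemma}\label{L:stress}
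For each wall flow there is a distribution $\tau$ in the variables $(x,s)$ such that
\begin{equation}\label{e:tau}
L(\vv,\varphi)=-\tau\big(\pa_z\varphi|_{z=0}\big)\quad\text{whenever }\varphi|_{z=0}=0 .
\end{equation}
If $\rho\in C_c^\infty([0,\infty))$ has integral one and $\rho_a=a^{-1}\rho(\cdot/a)$, then
\begin{equation}\label{e:tau2}
\tau(\chi)=\lim_{a\to0}\int\zeta\,\chi(x,s)\rho_a(z).
\end{equation}
If $v_1\ge0$ for $0<z<1$, then $\tau\ge0$.
\end{lemma}

\begin{proof}
Let $\eta$ be a cut-off equal to $1$ near $0$. If $\varphi=O(z^2)$, then $\varphi\,\eta(z/a)$ has bounded derivatives up to order two, and its support shrinks as $a\to0$. Since $\zeta$ and $\zeta\vv$ are locally integrable,
\[
L(\vv,\varphi)=L(\vv,\varphi\,\eta(z/a))\to0 .
\]
So for $\varphi$ vanishing on the wall, $L(\vv,\varphi)$ depends only on $\chi=\pa_z\varphi|_{z=0}$. This defines $\tau$.

Now take $\varphi=\chi\,\eta(z)\,a\,g(z/a)$, where $g(0)=0$, $g'(0)=1$ and $g''=-\rho$. The function $g$ is constant for large arguments, so $L(\vv,\varphi)=-\int\zeta\chi\rho_a+o(1)$. This is \eqref{e:tau2}. Finally,
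\[
\int\zeta\chi\rho_a=-\int v_1\chi\rho_a'+\int v_2\,\pa_x\chi\,\rho_a ,
\]
and the last integral is $O(a^{1/2})$. Choosing $\rho$ nonincreasing gives the last assertion.
\end{proof}

A random wall flow is \emph{stationary} if its law is invariant under translations in $x$ and in $s$. For a stationary field $h$ we write
\[
\av{h}(z)=\E\int_0^1\!\!\int_0^1h(x,z,s)\,dx\,ds .
\]

\begin{theorem}\label{T:Liouville}
Let $\vv$ be a stationary random wall flow such that
\begin{equation}\label{e:hyp}
\int_0^\infty\av{|\nabla\vv|^2}\,dz<\infty,\qquad\sup_{K\ge1}\frac1K\int_0^K\av{|\vv|}\,dz<\infty .
\end{equation}
If, almost surely, either $\tau\ge0$ or $\tau\le0$, then $\vv=0$ almost surely.
\end{theorem}

\begin{rem}
The sign condition cannot be dropped. The Stokes layer $v_1=\cos s-e^{-z/\sqrt2}\cos(s-z/\sqrt2)$, $v_2=0$, shifted in time by a uniformly distributed phase, satisfies \eqref{e:hyp}.
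\end{rem}

\begin{proof}
The event $\{\tau\ge0\}$ is invariant under translations, and the reflection $x\mapsto-x$ maps wall flows to wall flows and reverses the sign of $\tau$. By conditioning, we may therefore assume that $\tau\ge0$ almost surely. Constants $C$ may depend on the law of $\vv$. The first bound in \eqref{e:hyp} and Hardy's inequality give
\begin{equation}\label{e:Hardy}
\av{|\vv|^2}\le Cz,\qquad\av{|\psi|}\le Cz^{3/2},\qquad\int_0^\infty\frac{\av{|\zeta||\vv|}}{z}\,dz<\infty .
\end{equation}

\smallskip
\noindent\emph{Step 1: $\zeta\ge0$.}
Extend $\psi$ from $z>0$ as an odd function of $z$, and denote the corresponding vorticity and velocity by $\tilde\zeta$ and $\tilde\vv$. By \eqref{e:tau}, applied to $\varphi(x,z,s)-\varphi(x,-z,s)$,
\[
\int\tilde\zeta\,(\pa_s\varphi+\tilde\vv\cdot\nabla\varphi+\Delta\varphi)=-2\tau\big(\pa_z\varphi|_{z=0}\big)\quad\text{for all }\varphi\in C_c^\infty(\R^3).
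\]
Let $k_b$ be a radial, nonincreasing mollifier in space. If $\varphi\ge0$ is supported in $\{z>0\}$, then $\pa_z(k_b*\varphi)\ge0$ on the wall. Hence $\zeta_b=k_b*\tilde\zeta$ satisfies
\[
\pa_s\zeta_b+\vv\cdot\nabla\zeta_b-\Delta\zeta_b\ge r_b\quad\text{in }\{z>0\},\qquad\zeta_b|_{z=0}=0,
\]
where $r_b=\tilde\vv\cdot\nabla\zeta_b-k_b*\dv(\tilde\zeta\tilde\vv)$. Since $\tilde\zeta$ and $\nabla\tilde\vv$ belong to $L^2_{loc}$, the commutator lemma \cite[Lemma II.1]{DL89} shows that $r_b\to0$ in $L^1_{loc}(\R^3)$.

Let $\beta(r)=r_--\arctan r_-$. This function is $C^2$, convex and nonincreasing, with $|\beta'|\le1$. Let $\gamma(r)=\int_r^0\sqrt{\beta''}$. Then $0\le\beta(r),\gamma(r)\le|r|$, and $\gamma(r)>0$ for $r<0$. Multiply the inequality for $\zeta_b$ by $\beta'(\zeta_b)\varphi$, where $\varphi\ge0$ in $\{z>0\}$ and $\varphi|_{z=0}=0$. A further mollification in time justifies the chain rule. There are no boundary terms, because $\varphi$ and $\beta(\zeta_b)$ both vanish on the wall. Letting $b\to0$, we find
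\[
\int_{z>0}\varphi\,|\nabla\gamma(\zeta)|^2\le\int_{z>0}\beta(\zeta)\,(\pa_s\varphi+\vv\cdot\nabla\varphi+\Delta\varphi).
\]

Choose $\varphi=\chi(x,s)\theta(z)$ with $\chi\ge0$ and $\int\chi=1$, and take expectations. By stationarity, the terms containing derivatives of $\chi$ vanish. Let $\theta$ increase concavely from $0$ to $1$ on $[0,a]$, equal $1$ on $[a,Z]$, and decrease to $0$ on $[Z,2Z]$. Since $\beta(\zeta)\theta''\le0$ on $[0,a]$,
\[
\int_a^Z\av{|\nabla\gamma(\zeta)|^2}\,dz\le C\int_{(0,a)\cup(Z,2Z)}\frac{\av{|\zeta||\vv|}}{z}\,dz+\frac C{Z^2}\int_Z^{2Z}\av{|\zeta|}\,dz .
\]
By \eqref{e:hyp} and \eqref{e:Hardy}, the right-hand side tends to zero as $a\to0$ and $Z\to\infty$. So $\av{\gamma(\zeta)^2}$ does not depend on $z>0$. It is integrable in $z$, so it vanishes, and $\zeta\ge0$.

As $\av{\zeta}=\pa_z\av{v_1}$, the second bound in \eqref{e:hyp} now gives
\begin{equation}\label{e:mass}
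m:=\int_0^\infty\av{\zeta}\,dz<\infty .
\end{equation}

\smallskip
\noindent\emph{Step 2: the Poisson integral of $\zeta$ is constant along the wall.}
For $p=(x,z)$ with $z>0$, let
\[
P(p,x')=\frac1\pi\,\frac{z}{(x-x')^2+z^2},\qquad B(x',s)=\int P(p,x')\,\zeta(p,s)\,dp .
\]
Then $B\ge0$ is stationary, with mean $m$. Let $h\in C_c^\infty(\R)$ have integral zero, and let $H$ be its Poisson extension. It satisfies $|H|\le C(1+|p|)^{-2}$ and $|\nabla H|\le C(1+|p|)^{-3}$. Let $\eta_R$ be a cut-off at radius $R$. Both $\psi$ and $\nabla\psi$ vanish on the wall, so Green's formula gives
\[
\int\zeta H\eta_R\,dp=\int\psi\,\Delta(H\eta_R)\,dp .
\]
Here $|\Delta(H\eta_R)|\le CR^{-4}$. By \eqref{e:Hardy}, the right-hand side is $O(R^{-1/2})$ in $L^1$ with respect to probability and to $s$ in any bounded interval. The left-hand side converges to $\int Bh\,dx'$. Using a countable dense set of functions $h$, we conclude that almost surely
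\begin{equation}\label{e:B}
B(x',s)=B(s)\quad\text{for almost every }(x',s).
\end{equation}

\smallskip
\noindent\emph{Step 3: the Biot-Savart law for $v_2$.}
For $q=(x',z')$ let $q^*=(x',-z')$, and set
\[
\mathcal K(p,q)=-\frac1{2\pi}\,\pa_x\log\frac{|p-q|}{|p-q^*|}=-\frac2\pi\,\frac{(x-x')\,zz'}{|p-q|^2|p-q^*|^2}.
\]
This kernel is antisymmetric in $(p,q)$, and $\int|\mathcal K|\,dx'=\pi^{-1}\log\big((z+z')/|z-z'|\big)$. Let $W(p,s)=\int|\mathcal K(p,q)|\zeta(q,s)\,dq$. The inequalities of Minkowski and Cauchy-Schwarz give
\begin{equation}\label{e:W}
\av{W^2}^{\frac12}(z)\le\frac1\pi\int_0^\infty\log\frac{z+z'}{|z-z'|}\,\av{\zeta^2}^{\frac12}(z')\,dz'\le Cz^{\frac12}.
\end{equation}
For almost every $s$, the odd extension of $v_2-\int\mathcal K\zeta\,dq$ is harmonic in $\R^2$. By \eqref{e:Hardy} and \eqref{e:W}, the average of its modulus over the disk of radius $R$ has mean $O(R^{1/2})$. The interior gradient estimate, with $R\to\infty$, shows that it is constant. Being odd, it is zero. Thus
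\begin{equation}\label{e:BS}
v_2(p,s)=\int\mathcal K(p,q)\,\zeta(q,s)\,dq .
\end{equation}

\smallskip
\noindent\emph{Step 4: the momentum balance.}
For a stationary field $h$, let $\overline h(z,s)$ be the conditional expectation of $\int_0^1h\,dx$, given the events that are invariant under translations in $x$. The conditional laws are invariant under translations in $x$, and $\overline h$ is stationary in $s$. By \eqref{e:B}, $\overline{Bh}=B\overline h$. Averaging the vorticity equation gives
\begin{equation}\label{e:mean}
\pa_s\overline\zeta+\pa_z\overline{v_2\zeta}=\pa_z^2\overline\zeta\quad\text{in }\{z>0\}.
\end{equation}

Fix $\rho\in C_c^\infty((0,1))$ with $\rho\ge0$ and $\int\rho=1$. For $a>0$ and $\ell\ge2a$, define
\[
G(z)=e^{-z/\ell}\int_0^z\rho_a,\qquad\phi(z)=\int_0^zG,\qquad Y(s)=\frac1\ell\int_0^\infty\overline\zeta\,\phi\,dz .
\]
Then $0\le G\le1$ and $\phi(z)\le\min(z,\ell)$. For $z\ge2a$ we also have $\phi(z)\ge\min(z,\ell)/(2e)$.

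Test \eqref{e:mean} with $\phi$, cut off at height $Z$. The errors due to the cut-off tend to zero in the mean as $Z\to\infty$, by \eqref{e:Hardy} and \eqref{e:mass}. So $Y$ is locally absolutely continuous, $Y'$ is stationary and integrable, and
\begin{equation}\label{e:Y}
\ell\,Y'=\int\overline\zeta\,G'\,dz+J\ \ge\ \frac1e\int\overline\zeta\rho_a\,dz-\frac1\ell\int\overline\zeta\,dz-|J|,
\end{equation}
where $J=\int\overline{v_2\zeta}\,G\,dz$.

We insert \eqref{e:BS} in $J$. The resulting integral converges absolutely, by \eqref{e:W}. Split it according to whether $z<z'$ or $z>z'$, and exchange $p$ and $q$ in the second part. Antisymmetry of $\mathcal K$ and invariance in $x$ give
\[
J=\iint_{0<z<z'}\int_\R\mathcal K(p,q)\,\big(G(z)-G(z')\big)\,\overline{\zeta(p)\zeta(q)}\;d(x-x')\,dz\,dz' .
\]
The part with $z<2a$ is bounded by
\[
I_a=\int_0^{2a}\overline{\zeta W}\,dz,
\]
and the mean of $I_a$ is at most $Ca$, by \eqref{e:W}.

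For $2a\le z<z'$, convexity of the exponential gives
\[
z'\,\frac{G(z)-G(z')}{z'-z}\le1-e^{-z'/\ell}\le\min(1,z'/\ell).
\]
Moreover $|x-x'|\le|p-q|$, $z'-z\le|p-q|$ and $z|p-q^*|^{-2}\le\pi P(p,x')$. Therefore
\[
|\mathcal K(p,q)|\,|G(z)-G(z')|\le2P(p,x')\min(1,z'/\ell)\le4e\,P(p,x')\,\frac{\phi(z')}{\ell}.
\]
Integrating first in $p$, and using $\zeta\ge0$ and \eqref{e:B}, we arrive at
\begin{equation}\label{e:J}
|J|\le I_a+4e\,BY .
\end{equation}

The product $BY$ need not be integrable, so we divide \eqref{e:Y} by $1+Y$. Since $\log(1+Y)$ is stationary and integrable, its derivative has mean zero. With $\av{\cdot}$ now denoting the mean over probability and time, \eqref{e:Y} and \eqref{e:J} give
\[
\frac1e\,\Big\langle\frac{\int\overline\zeta\rho_a\,dz}{1+Y}\Big\rangle\le\frac m\ell+Ca+4e\,\Big\langle\frac{BY}{1+Y}\Big\rangle .
\]
Let $\ell\to\infty$. By \eqref{e:mass}, $Y\le\int\overline\zeta\min(1,z/\ell)\,dz\to0$ almost everywhere. As $B$ is integrable, dominated convergence yields
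\[
\int\av{\zeta}\,\rho_a\,dz\le Ca .
\]

\smallskip
\noindent\emph{Step 5: conclusion.}
The last bound and \eqref{e:tau2} show that $\tau=0$ almost surely. Step 1, applied to the reflected flow, now gives $\zeta\le0$. Hence $\zeta=0$, and $v_2=0$ by \eqref{e:BS}. Then $\pa_zv_1=0$, and $v_1=0$ by the no-slip condition.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}\label{S:proof}

Suppose first that \eqref{e:VV} holds. Then $D^\eps\to0$, and by \eqref{e:Poincare},
\[
\frac1\eps\int_0^T\!\!\int_{\Gamma_{K\eps}}|\uu^\eps|\le\kap K^{3/2}(D^\eps)^{1/2}\to0 .
\]
This implies \eqref{M}, and also $F^\eps_\pm\to0$ in $L^1(\Sigma)$.

Now assume \eqref{M} and one of \eqref{S}, \eqref{F}. We have $|\uu^0|\le|U|+\kap\eps$ in $\Gamma_\eps$. By Corollary \ref{C:Kato}, it is therefore enough to show that every sequence $\eps\to0$ has a subsequence along which
\begin{equation}\label{e:goal}
\int_{\Sigma_0}\int_0^1|\uu^\eps(\xi-\eps z\n,t)|\,dz\,d\xi\,dt\to0 .
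\end{equation}
We may assume that the open set $\Sigma_0$ is not empty.

Extend $\uu^\eps$ by zero outside $\Omega\times(0,T)$. Choose $(\xi,t)$ uniformly at random in $\Sigma_0$, let $O_\xi$ be the rotation with columns $\tg(\xi)$ and $-\n(\xi)$, and set
\[
\vv^\eps(x,z,s)=O_\xi^T\,\uu^\eps\big(\xi+\eps O_\xi(x,z),\,t+\eps s\big).
\]
This is a random element of $\mathcal X$. Let $Q_R=B_R\times(-R,R)$, where $B_R$ is the disk of radius $R$. On $B_R$, the rescaled domain is $\{z>\sigma^\eps(x)\}$, and $\sigma^\eps\to0$ in $C^\infty$, uniformly in $\xi$. Except on an event of probability $O(R\eps)$, we have $R\eps<t<T-R\eps$. In that case, on the part of $Q_R$ in the rescaled domain,
\begin{equation}\label{e:rescaled}
\pa_s\zeta^\eps+\vv^\eps\cdot\nabla\zeta^\eps-\Delta\zeta^\eps=O(\eps^2),
\end{equation}
and the boundary value of $\zeta^\eps$ is $\tau^\eps$.

For fixed $x$ and $K$, and small $\eps$, the map $(\xi,z)\mapsto\xi+\eps O_\xi(x,z)$ is injective on $\Gamma\times(-K,K)$, with Jacobian $\eps(1+o(1))$. Hence, for unit intervals $I$ and $I'$,
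\begin{equation}\label{e:grad}
\limsup_{\eps\to0}\ \E\int_I\int_{I'}\int_{-K}^K|\nabla\vv^\eps|^2\,dz\,dx\,ds\le\frac{\limsup D^\eps}{|\Sigma_0|}\le\kap ,
\end{equation}
with $\kap$ independent of $K$.

\emph{Tightness.} Fix $R$ and $A$. Consider the restrictions to $Q_R$ of all the fields $\vv^\eps$, for $\eps$ in our sequence, such that $R\eps<t<T-R\eps$ and $\int_{Q_R}|\nabla\vv^\eps|^2\le A$. This set is precompact in $L^2(Q_R)$. Indeed, for each single $\eps$ this follows from the continuity of rigid motions on $L^2$, and for $\eps\to0$ it follows from Lemma \ref{L:compact}. By \eqref{e:grad}, $\vv^\eps$ lies outside this set with probability at most $C_R/A+o(1)$. So the laws are tight on $\mathcal X$, and a subsequence converges in law to some $\vv$.

\emph{The limit is a stationary wall flow.} By lower semicontinuity and \eqref{e:grad}, $\nabla\vv\in L^2_{loc}$ almost surely. Clearly $\vv$ is divergence free and vanishes for $z<0$. By \eqref{e:L} and \eqref{e:rescaled}, it is a wall flow.

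Move the base point by $\eps a$ in arc length and by $\eps b$ in time. This changes its law by $o(1)$ in total variation. It changes $\vv^\eps$ by a rigid motion that converges to the translation by $(a,0,b)$. By tightness, the law of $\vv$ is invariant under that translation.

The first bound in \eqref{e:hyp} follows from \eqref{e:grad}. By \eqref{e:grad} and Poincar\'e's inequality, $\vv^\eps$ is bounded in mean square on bounded sets, so its local $L^1$ norms are uniformly integrable. The change of variables used for \eqref{e:grad} then gives
\begin{equation}\label{e:limit}
\int_0^K\av{|\vv|}\,dz=\lim_{\eps\to0}\frac1{|\Sigma_0|}\int_{\Sigma_0}\int_0^K|\uu^\eps(\xi-\eps z\n,t)|\,dz\,d\xi\,dt .
\end{equation}
So \eqref{M} implies the second bound in \eqref{e:hyp}.

\emph{The shear stress has a sign.} Assume \eqref{S}. Let $\mathcal C$ be the cone of test functions with $\varphi=0$ and $\pa_z\varphi\ge0$ on $\{z=0\}$. For $\varphi\in\mathcal C$, put $\varphi^\eps(x,z,s)=\varphi(x,z-\sigma^\eps(x),s)$. By \eqref{e:rescaled} and Green's formula, $-L(\vv^\eps,\varphi^\eps)$ equals, up to $O(\eps^2)$, the integral over the rescaled wall of $\tau^\eps$ times the inward normal derivative of $\varphi^\eps$. That derivative is bounded and nonnegative. Thus, for $\varphi_1,\varphi_2\in\mathcal C$ and $K$ large,
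\[
\min\big(L(\vv^\eps,\varphi_1^\eps)_+,\,L(\vv^\eps,\varphi_2^\eps)_-\big)\le C\min(S^\eps_-,S^\eps_+)+O(\eps^2),
\]
and the right-hand side tends to zero in probability. By \eqref{e:L}, $\min(L(\vv,\varphi_1)_+,L(\vv,\varphi_2)_-)=0$ almost surely. Apply this to a countable dense subset of $\mathcal C$. Almost surely, $L(\vv,\cdot)$ has one sign on $\mathcal C$. By \eqref{e:tau}, either $\tau\ge0$ or $\tau\le0$.

Assume instead \eqref{F}. Passing to the limit, we find that almost surely, for every integer $K$, one of $(v_1)_+$ and $(v_1)_-$ vanishes on $Q_K\cap\{0<z<1\}$. So $v_1$ has one sign in $\{0<z<1\}$, and $\tau$ has a sign by Lemma \ref{L:stress}.

In both cases Theorem \ref{T:Liouville} gives $\vv=0$, and \eqref{e:goal} follows from \eqref{e:limit}. \qed

\begin{proof}[Proof of Corollary \ref{C:cases}]
Condition \eqref{M} holds, so we need only check \eqref{S}.

In case (a), a covering argument shows that the $3K\eps$-neighborhood of $\{\tau^\eps=0\}$ also has measure tending to zero. Outside it, $\tau^\eps$ has no zero in the cell, and one of $S^\eps_\pm$ vanishes.

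In case (b), $S^\eps_-\to0$ in $L^1$ on compact subsets of $\{U>0\}$, and $S^\eps_+\to0$ in $L^1$ on compact subsets of $\{U<0\}$.

In case (c), $\min(S^\eps_+,S^\eps_-)$ at $(\xi,t)$ is at most $\eps^{-2}$ times the integral of $|\tau^\eps-\tau^\eps(\xi,t)|$ over the cell. This tends to zero in $L^1(\Sigma)$, because translations are equicontinuous on a precompact set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:sign}]
Suppose that $\omega^\eps\ge-M$ on $\Sigma$; the other case is the same. Multiply \eqref{e:vort} by $\beta'(\omega^\eps+M)$, where $\beta$ is a smooth convex approximation of $r_-$ that vanishes for $r\ge0$. The boundary term is zero. Together with Lemma \ref{L:initial}, this gives $\int_\Omega(\omega^\eps(t)+M)_-\le\kap$. Since $\int_\Omega\omega^\eps(t)=0$ for $t>0$, we get $\|\omega^\eps(t)\|_{L^1}\le\kap(1+M)$, and \eqref{M} follows. Also $\tau^\eps\le\eps M$, so $S^\eps_+\to0$ uniformly. Theorem \ref{T:main} applies.
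\end{proof}

\section{Bounded flows with integrable vorticity}\label{S:bounded}

In this section $n=2$ or $3$, and no sign is assumed. For bounded flows in a half-plane, the limit was proved in \cite{CEIV17} when a tangential derivative of the velocity is uniformly integrable near the wall. The following result needs only a bound on the mass of the vorticity, and allows that bound to grow.

\begin{theorem}\label{T:bounded}
For small $\eps$,
\[
\Err\le\frac{\kap}{\log(1/\eps)}\Big(1+\int_0^T\|\uu^\eps\|_{L^\infty}\|\omega^\eps\|_{L^1}\,dt\Big).
\]
In particular, \eqref{e:VV} holds if $\uu^\eps$ is bounded and $\|\omega^\eps\|_{L^1(\Omega\times(0,T))}=o(\log(1/\eps))$.
\end{theorem}

\begin{proof}
We spread the corrector over logarithmically many scales. Let $N=\log(1/\eps)$, and let $\eta$ be smooth, with $\eta=1$ on $(-\infty,0]$ and $\eta=0$ on $[\frac12,\infty)$. In Lemma \ref{L:Kato}, take
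\[
\delta=\eps^{2/3},\qquad g(z)=z\,\eta\Big(\frac{12}{N}\log\frac{z}{\eps^{3/4}}\Big).
\]
Then $|g''|\le\kap/(Nz)$ and $|g'''|\le\kap z^{-2}$, and both vanish for $z<\eps^{3/4}$. By \eqref{e:Poincare} and the Cauchy-Schwarz inequality, the term containing $g'''$ is at most $\kap\,\eps\cdot\eps^{-1/2}\cdot\eps^{-3/8}=\kap\eps^{1/8}$. By Lemma \ref{L:Green}, the term containing $g''$ is at most
\[
\frac\kap N\int_0^T\|\uu^\eps\|_{L^\infty}\int_\Omega\frac{|\uu^\eps\cdot\nabla d|}{d}\le\frac\kap N\int_0^T\|\uu^\eps\|_{L^\infty}\|\omega^\eps\|_{L^1}\,dt .
\]
The remaining terms are positive powers of $\eps$.
\end{proof}

\appendix

\section{A few auxiliary results}

We begin with two inequalities at the $L^1$ endpoint. The second is a Hardy inequality for the normal component of the velocity.

\begin{lemma}\label{L:Green}
Let $n=2$ or $3$. For $\uu\in V$ and $\delta>0$,
\[
\frac1\delta\int_{\Gamma_\delta}|\uu|\le\kap\|\curl\uu\|_{L^1},\qquad\int_\Omega\frac{|\uu\cdot\nabla d|}{d}\le\kap\|\curl\uu\|_{L^1}.
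\]
\end{lemma}

\begin{proof}
By density, we may assume that $\uu\in C_c^\infty(\Omega)$. Let $\mathcal G(p,q)$ be the Dirichlet Green function of $\Omega$, and let $r=|p-q|$. We use the classical bounds
\[
|\pa_p^\alpha\pa_q^\beta\mathcal G|\le C_{\alpha\beta}\,r^{2-n-|\alpha|-|\beta|},\qquad|\alpha|+|\beta|\ge1,
\]
which hold up to the boundary \cite{Kra67}. Since $\mathcal G$ vanishes when $p\in\Gamma$, they imply
\[
|\mathcal G|\le\kap\,d(p)\,r^{1-n},\qquad|\nabla_q\mathcal G|\le\kap\,r^{1-n}\min(1,d(p)/r).
\]

Let $A_{ij}=\pa_ju_i-\pa_iu_j$, so that $\Delta u_i=\pa_jA_{ij}$. Then $|\uu(p)|\le\kap\int|\nabla_q\mathcal G|\,|\curl\uu|\,dq$. The integral of $\min(r^{1-n},\delta r^{-n})$ over $p\in\Gamma_\delta$ is at most $\kap\delta$. This gives the first inequality, and in particular $\|\uu\|_{L^1}\le\kap\|\curl\uu\|_{L^1}$.

For the second, a direct computation gives
\[
\Delta(\uu\cdot\nabla d)=\dv\boldsymbol F-\uu\cdot\nabla\Delta d,\qquad F_j=A_{ij}\pa_id+2u_i\pa_i\pa_jd .
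\]
Near $\Gamma$ we have $\boldsymbol F\cdot\nabla d=0$, because $A$ is antisymmetric and $|\nabla d|=1$. So there is a smooth matrix field $\mathcal P$, equal near $\Gamma$ to the projection onto $(\nabla d)^\perp$, such that $\boldsymbol F\cdot\nabla_q\mathcal G=\boldsymbol F\cdot\mathcal P(q)\nabla_q\mathcal G$. The kernel $\mathcal P(q)\nabla_q\mathcal G$ vanishes when either $p$ or $q$ lies on $\Gamma$. Integrating the derivative bounds along normal segments, we obtain
\[
|\mathcal P(q)\nabla_q\mathcal G|\le\kap\,r^{1-n}\min(1,d(p)/r)\min(1,d(q)/r).
\]
For a small constant $c$, the quotient of this kernel by $d(p)$ is at most $\kap r^{1-n}/d(q)$ if $r<c\,d(q)$, and at most $\kap\,d(q)r^{-n-1}$ otherwise. Its integral in $p$ is therefore bounded, uniformly in $q$. So is that of $|\mathcal G|/d(p)$. Hence $\int|\uu\cdot\nabla d|/d\le\kap(\|\boldsymbol F\|_{L^1}+\|\uu\|_{L^1})\le\kap\|\curl\uu\|_{L^1}$.
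\end{proof}

The next lemma deals with the initial layer caused by ill-prepared data.

\begin{lemma}\label{L:initial}
Let $n=2$. For each $\eps$, $\ \liminf_{t\downarrow0}\|\omega^\eps(t)\|_{L^1}\le\kap$.
\end{lemma}

\begin{proof}
Fix $\eps$, and let $\delta/\eps$ be small. Set $t=\delta^2/\eps$ and $D=\eps\int_0^t\|\nabla\uu^\eps\|_{L^2}^2$. Let $\Tht_0$ be the corrector \eqref{e:corrector} at time zero, with $g(z)=z\eta(z/\delta)$. By the energy equality,
\[
D\le(\uu_0-\uu^\eps(t),\uu_0)-\tfrac12\|\uu_0-\uu^\eps(t)\|_{L^2}^2+\kap t\le(\uu_0-\uu^\eps(t),\uu_0-\Tht_0)+\kap\delta .
\]
Testing \eqref{e:NSE} with $\uu_0-\Tht_0\in V$ bounds the last scalar product by $\kap((\delta D)^{1/2}+\delta D/\eps+t)$. Hence $D\le\kap\delta$.

In $\Omega$ we have $(\pa_t+\uu^\eps\cdot\nabla-\eps\Delta)|\omega^\eps|\le|\curl\f|$. This is valid down to time zero by the commutator lemma, as in Step 1 of Section \ref{S:Liouville}. Test it with a function of $d/\delta$ that vanishes on $\Gamma_{\delta/2}$ and equals $1$ outside $\Gamma_\delta$. For almost every $t'<t$,
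\[
\int_{\Omega\setminus\Gamma_\delta}|\omega^\eps(t')|\le\kap+\kap\int_0^t\!\!\int_{\Gamma_\delta}\Big(\frac\eps{\delta^2}+\frac{|\uu^\eps|}\delta\Big)|\omega^\eps|\le\kap+\kap\Big(\frac D\delta\Big)^{\frac12}+\frac{\kap D}\eps\le\kap .
\]
The average of $\int_{\Gamma_\delta}|\omega^\eps(t')|$ over $t'\in(0,t)$ is also at most $\kap(D/\delta)^{1/2}\le\kap$. Now let $\delta\to0$.
\end{proof}

Lastly, we prove the compactness used in Section \ref{S:proof}. It requires no bound on the pressure.

\begin{lemma}\label{L:compact}
Let $\vv^j$ be divergence-free fields on $Q_R$, with $\nabla\vv^j$ bounded in $L^2(Q_R)$, and let $\delta_j\to0$. Suppose that $\vv^j=0$ for $z<-\delta_j$, and that $\pa_s\zeta^j+\vv^j\cdot\nabla\zeta^j-\Delta\zeta^j$ is bounded on $Q_R\cap\{z>\delta_j\}$, uniformly in $j$. Then $(\vv^j)$ is precompact in $L^2(Q_R)$.
\end{lemma}

\begin{proof}
Let $(\varphi_i)$ be a sequence in $C_c^\infty(B_R\cap\{z>0\})$ that is dense in $L^2$ of the half-disk. We claim that for each $\lambda>0$ there is an integer $N$ such that
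\begin{equation}\label{e:Ehrling}
\|\ww\|_{L^2(B_R)}\le\lambda\|\nabla\ww\|_{L^2(B_R)}+N\sum_{i\le N}|(\curl\ww,\varphi_i)|
\end{equation}
for every divergence-free $\ww\in H^1(B_R)$ that vanishes for $z<-1/N$. If not, Rellich's theorem produces a field of norm one that vanishes for $z<0$ and is divergence and curl free for $z>0$. Then $w_1-iw_2$ is holomorphic in the half-disk and has zero trace on the diameter. So $\ww=0$, a contradiction.

By Poincar\'e's inequality, $\vv^j$ is bounded in $L^2(-R,R;H^1(B_R))$. For each $i$, the equation shows that $s\mapsto(\zeta^j(s),\varphi_i)$ is bounded in $W^{1,1}(-R,R)$ for large $j$. Along a subsequence, all of these functions converge in $L^2(-R,R)$. Applying \eqref{e:Ehrling} to $\vv^j-\vv^k$ shows that this subsequence is Cauchy in $L^2(Q_R)$.
\end{proof}

\end{document}
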